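# Martin's axiom does not yield uncountable biorthogonal systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming $V=L$, we construct a nonseparable Banach space that has no uncountable biorthogonal system, and no support set, in any ccc forcing extension. Thus $\mathrm{MA}+\neg\mathrm{CH}$ does not imply that every nonseparable Banach space has an uncountable biorthogonal system. This answers a question of Koszmider. The space has Corson's property (C), while its dual ball has uncountable weak\* tightness. This answers, for general Banach spaces, a question going back to Pol.

## 1. Introduction

Banach spaces are real, and dual balls carry the weak\* topology. A family $(y_\alpha,g_\alpha)_{\alpha<\omega_1}$ in $X\times X^*$ is *semi-biorthogonal* if $g_\alpha(y_\beta)$ is $0$ for $\beta<\alpha$, is $1$ for $\beta=\alpha$, and is nonnegative for $\beta>\alpha$. Such a family exists if and only if $X$ has a *support set*, that is, a nonempty closed convex set all of whose points are proper support points [2].

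### Previous results

Nonseparable spaces without uncountable biorthogonal systems were constructed by Kunen under CH, by Shelah under $\diamondsuit$, and by Todorcevic under $\mathfrak b=\omega_1$ (see [4]). Koszmider [6] and Lopez-Abad and Todorcevic [8] forced nonseparable spaces without support sets, answering a question of Rolewicz.

In the other direction, Todorcevic [12] proved that every nonseparable Banach space has an uncountable biorthogonal system if $\mathrm{MA}(\omega_1)$ and the P-ideal dichotomy (PID) both hold. He also showed that $\mathrm{MA}+\neg\mathrm{CH}$ suffices for spaces $C(K)$ with $K$ zero-dimensional. Brech and Todorcevic showed that $\mathrm{PID}+\mathfrak b>\omega_1$ suffices for Asplund spaces (see [1]). Koszmider asked [7, Question 2.7]:

> Does Martin's axiom with the negation of CH imply that every nonseparable Banach space has an uncountable biorthogonal system?

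A space $X$ has *property (C)* if every family of closed convex sets with empty intersection has a countable subfamily with empty intersection. Pol [10] proved that this holds if and only if every point in the closure of a convex set $A\subseteq B_{X^*}$ is in the closure of a countable subset of $A$. If every such point is the limit of a sequence from $A$, then $X$ has *property* $(\mathcal E)$. This implies *property* $(\mathcal E')$: sequentially closed convex subsets of $B_{X^*}$ are closed.

Property (C) implies countable tightness of $B_{X^*}$ for $X=C(K)$ under $\mathrm{MA}(\omega_1)$ [5], and for all $X$ under PFA [9]. Martínez-Cervantes and Poveda [9] record that the general implication is open both in ZFC and under $\mathrm{MA}+\neg\mathrm{CH}$. They also ask whether $(\mathcal E')$ implies that $B_{X^*}$ is sequential.

### New results

**Theorem A.** *Assume $V=L$. There is a Banach space of density $\omega_1$ whose completion in every ccc forcing extension, including the trivial one,*

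1. *has no uncountable semi-biorthogonal system;*
2. *has properties (C) and $(\mathcal E)$;*
3. *has a dual ball of uncountable tightness.*

Since $\mathrm{MA}+\neg\mathrm{CH}$ holds in a ccc extension of $L$, all the questions above have negative answers.

**Corollary B.** *If ZFC is consistent, then $\mathrm{ZFC}+\mathrm{MA}+\neg\mathrm{CH}$ proves none of the following.*

- *Every nonseparable Banach space has an uncountable biorthogonal system.*
- *Every nonseparable Banach space has a support set.*
- *Property (C) implies that the dual ball has countable tightness.*
- *Property $(\mathcal E')$ implies that the dual ball is sequential.*

All four statements follow from PFA [9, 12]. We do not decide Pol's question in ZFC for spaces of the form $C(K)$.

## 2. Free sequences as the obstruction

Our starting point is the dichotomy at the core of Reznichenko's paper [11, §3], which he traces to Todorcevic. Either the natural poset of finite discrete sets is ccc, or an antichain in it produces a free sequence in a finite power of the dual family. Here is its linear form.

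We use Malykhin's theorem that finite products of countably tight compacta are countably tight. Such compacta contain no free $\omega_1$-sequences (see [11, §2]).

**Proposition 1** ($\mathrm{MA}(\omega_1)$). *If $Y$ is nonseparable and $B_{Y^*}$ is countably tight, then $Y$ has an uncountable biorthogonal system.*

*Proof.* Choose $\|y_\alpha\|\le2$ and $\|f_\alpha\|=1$ with $f_\alpha(y_\alpha)=1$ and $f_\alpha(y_\beta)=0$ for $\beta<\alpha<\omega_1$. Consider the poset of finite $p\subseteq\omega_1$ such that $\sum_{\alpha\in p\cap\beta}|f_\alpha(y_\beta)|<1/2$ for all $\beta\in p$.

Suppose it is not ccc. Then it has an antichain $(r\cup p_\xi)_{\xi<\omega_1}$ with $r<p_\xi<p_\eta$ for $\xi<\eta$, with $|p_\xi|=m$, and with all the sums below $1/2-\varepsilon$. For $\xi<\eta$, some $\beta\in p_\eta$ satisfies $\sum_{\alpha\in p_\xi}|f_\alpha(y_\beta)|\ge\varepsilon$. For $\xi>\eta$ these sums vanish. So the tuples $(f_\alpha)_{\alpha\in p_{\xi+1}}$ form a free sequence in $(B_{Y^*})^m$, which is impossible.

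Hence there is an uncountable $A$ all of whose finite subsets are conditions. The operator on $\ell_1(A)$ given by $(Ta)_\alpha=f_\alpha(\sum a_\beta y_\beta)$ is within $1/2$ of the identity. The vectors $\sum_\beta(T^{-1}e_\alpha)_\beta\,y_\beta$ and the functionals $f_\alpha$, $\alpha\in A$, are biorthogonal. ∎

We use this dichotomy in reverse. For every ccc name for a suitable sequence of functionals, we build the second alternative into the space in advance. The vectors witnessing freeness are prescribed only up to a sign on each of a sequence of intervals. This sign ambiguity is what gives property (C).

Two topological constructions also influenced the proof. One is Pavlov's use of $\diamondsuit^+$ to build a perfect preimage of $\omega_1$ with a small diagonal. The other is the twisted preimages of $\omega_1$ of Fremlin and Nyikos.

From now on the ground model satisfies $V=L$.

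## 3. A guessing sequence

The following is a variant of Jensen's $\diamondsuit^+$ and Devlin's $\diamondsuit^\sharp$ [3].

**Lemma 2.** *There are countable transitive models $N_\delta$ $(\delta<\omega_1)$ of $\mathrm{ZF}^-$ such that:*

(a) *for every $A:\omega_1\to H(\omega_1)$ there is a club $C$ with $A{\restriction}\delta,\ C\cap\delta\in N_\delta$ for all $\delta\in C$;*

(b) *every element of $H(\omega_2)$ belongs to a countable $M\prec H(\omega_2)$ whose transitive collapse is $N_{M\cap\omega_1}$.*

Models $M$ as in (b) are called *good*.

*Proof.* Call $\delta$ *special* if $\delta=M\cap\omega_1$, where $M$ is the Skolem hull of a single element in $H(\omega_2)=L_{\omega_2}$. Let $L_\beta$ be the collapse of $M$. Then $\delta$ is uncountable in $L_\beta$, but countable in every transitive model of $\mathrm{ZF}^-$ that has $L_\beta$ as an element. So $\delta$ determines $\beta$, and we put $N_\delta=L_\beta$. This gives (b). For other $\delta$, let $N_\delta=L_\beta$ be a countable model of $\mathrm{ZF}^-$ in which $\delta$ is countable.

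Given $A$, let $\theta$ be least with $A\in L_\theta\models\mathrm{ZF}^-$. Let $C$ be the club of those $\delta$ for which the hull of $\delta\cup\{A\}$ in $L_\theta$ meets $\omega_1$ in $\delta$. Fix $\delta\in C$, let $L_{\theta'}$ be the collapse of this hull, and write $N_\delta=L_\beta$.

Since $\delta$ is uncountable in $L_{\theta'}$, we have $\theta'\le\beta$, and equality requires $\delta$ to be special. But for special $\delta$, the model $L_\beta$ satisfies "every set belongs to some $L_\nu\models\mathrm{ZF}^-$", and $L_{\theta'}$ does not. Thus $L_{\theta'}\in N_\delta$. Finally, $A{\restriction}\delta\in L_{\theta'}$, and $C\cap\delta$ is defined from $L_{\theta'}$ and $A{\restriction}\delta$ just as $C$ was defined from $L_\theta$ and $A$. ∎

## 4. Systems

Our vectors are bounded $\ell_1$-valued functions on sets of countable ordinals, extended by zero. Those with bounded support are regarded as hereditarily countable sets. Write
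$$\|x\|_I=\sup_{\zeta\in I}\|x(\zeta)\|_1,\qquad |x|_\gamma=\|x\|_{[0,\gamma]},\qquad \|x\|=\|x\|_{\omega_1}.$$
For finite tuples we take the maximum over the coordinates.

A *system* of length $\lambda\le\omega_1$ is a family $t=(t^\delta_k:\delta<\lambda,\ k<\omega)$. It determines separable Banach spaces $X_\delta\subseteq E_\delta$ of functions on $[0,\delta]$ by the following recursion. Put $X_{<0}=\{0\}$, let $X_{<\delta}$ be the closure of $\bigcup_{\gamma<\delta}X_\gamma$ for $\delta>0$, and let
$$T_\delta=\{x:\delta\to\ell_1\text{ bounded}: x{\restriction}[0,\gamma]\in E_\gamma\text{ for all }\gamma<\delta\}.$$
We require that $t^\delta_k\in T_\delta$, that $\|t_k^\delta\|\le2$, and, for $\delta>0$, that
$$\sum_kc_kt^\delta_k\notin X_{<\delta}\quad\text{whenever }0\ne c\in\ell_1. \tag{I}$$
Let $x^\delta_k$ extend $t^\delta_k$ by the value $e_k$ at $\delta$, and put $S_\delta c=\sum_kc_kx_k^\delta$. Define
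$$E_\delta=X_{<\delta}+S_\delta(\ell_1),\qquad X_\delta=X_{<\delta}+\{S_\delta c: c_k=0\text{ for odd }k\}.$$
These spaces are closed because $(S_\delta c)(\delta)=c$. By induction, $X_{<\delta}\subseteq T_\delta$.

At successor levels we always require $t_k^{\gamma+1}=2^{-k}x^\gamma_{2k+1}$. This satisfies (I), as one sees by evaluating at $\gamma$.

A system of length $\omega_1$ yields the Banach space $X=\bigcup_\delta X_\delta$ of density $\omega_1$. The next lemma is a theorem of ZFC.

**Lemma 3.** *For a system of length $\omega_1$ the following hold.*

(a) *If $x\in X$, then $x{\restriction}[0,\delta]=x_0+S_\delta(x(\delta))$ with $x_0\in X_{<\delta}$. If $x(\delta)=0$, then $x=x_0$.*

(b) *If $f\in X^*$, then $|f(x)|\le\|f\|\,|x|_\beta$ on $X$ for all large $\beta$. If $f$ also vanishes on $X_\alpha$, then $|f(x)|\le2\|f\|\,\|x\|_{(\alpha,\beta]}$ on $X$ for all large $\beta$.*

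(c) *For every $\gamma$ there is $\gamma^*>\gamma$ such that, for all $x\in X$ and $\varepsilon>0$, some $x'\in X_{\gamma^*}$ satisfies $\|x'\|\le|x|_{\gamma^*}$ and $|x-x'|_\gamma<\varepsilon$.*

We always take the least such $\gamma^*$.

*Proof.* (a) The first assertion says that $x{\restriction}[0,\delta]\in E_\delta$. Suppose $x(\delta)=0$ and $x\neq x_0$. Apply the first assertion to $x-x_0$ at the least level where it is nonzero. This contradicts (I).

(b) Extend $f$, with the same norm, to all bounded functions $\omega_1\to\ell_1$. Let $a(I)$ be its norm on the functions supported in $I$. Then $a$ is finitely additive, and $a([0,\beta])$ is eventually constant. So, for large $\beta$, $f$ kills all functions with bounded support above $\beta$. This gives the first inequality. For the second, apply the first to $x-x_0$, where $x_0\in X_\alpha$ comes from (a) with $\delta=\alpha+1$.

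(c) The seminorm $|\cdot|_\gamma$ is separable on $X$. So the set $F$ of $|\cdot|_\gamma$-continuous members of $B_{X^*}$ is a countable union of metrizable compacta, and is separable. Applying (b) to a countable dense subset gives $\beta>\gamma$ with $|f(x)|\le|x|_\beta$ for all $f\in F$ and $x\in X$. By Hahn–Banach, every $x$ with $|x|_\beta\le1$ lies in the $|\cdot|_\gamma$-closure of $B_X$. Increase $\beta$ so that $B_{X_\beta}$ is $|\cdot|_\gamma$-dense in $B_X$. Then $\beta$ is as required. ∎

**Gluing.** Suppose $\delta_0<\delta_1<\cdots$ has supremum $\delta$, the vectors $w_n\in X_{\delta_{n+1}}$ are bounded, and $\sum_n|w_n|_{\delta_n}<\infty$. Then $\sum_nw_n$ converges uniformly on each $[0,\gamma]$, $\gamma<\delta$, to an element of $T_\delta$. On $(\delta_n,\delta_{n+1}]$ this element differs from $w_n$ by at most $\sum_{l>n}|w_l|_{\delta_l}$.

## 5. Tubes

Let $\lambda$ be a limit ordinal not exceeding the length of the system, and let $K\subseteq\omega$ be finite and nonempty. Consider a pair $D=(C,(Z_\gamma)_{\gamma\in C})$ of the following form:

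- $C=C_D$ is a club in $\lambda$, and $\gamma^+$ denotes the successor of $\gamma$ in $C$;
- $Z_\gamma=-Z_\gamma$ is a nonempty countable subset of $(X_{\gamma^+})^K$, given together with an enumeration by $\omega$.

A *thread* of $D$ is a $K$-tuple $g$ of functions on $(\min C,\lambda)$ that agrees with a member of $Z_\gamma$ on each *block* $(\gamma,\gamma^+]$ and satisfies $\|g_k(\zeta)\|_1\le1$ at each limit point $\zeta$ of $C$. Threads can be negated, and they can be spliced at points of $C$. Let $|D|$ be the supremum of $1$ and the norms of all threads.

For $\gamma<\gamma'$ in $C$, an *$\varepsilon$-solution on $(\gamma,\gamma']$* is a tuple $w\in(X_{\gamma'})^K$ such that
$$|w|_\gamma<\varepsilon\quad\text{and}\quad\|w-g\|_{(\gamma,\gamma']}<\varepsilon\ \text{ for some thread }g.$$
The sum of $\varepsilon$-solutions on two adjacent intervals is a $2\varepsilon$-solution on their union.

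We call $D$ a *tube of length $\lambda$* if $|D|<2$ and $\varepsilon$-solutions exist for all $\varepsilon>0$ and all $\gamma<\gamma'$ in $C$. The *trivial tube* has $C=\lambda$ and $Z_\gamma=\{0\}$.

A system is *regular* if each of its limit levels $\delta>0$ satisfies the following.

**(R)** For every tube $D\in N_\delta$ of length $\delta$, every $\gamma\in C_D$ and every $\varepsilon>0$, there are even numbers $(j_k)_{k\in K}$ and a thread $g$ such that $w=(t^\delta_{j_k})_{k\in K}$ satisfies $|w|_\gamma<\varepsilon$ and $\|w-g\|_{(\gamma,\delta)}<\varepsilon$.

**Lemma 4.** *A regular system of countable length $\delta$ extends to a regular system of length $\delta+1$.*

*Proof.* Only limit $\delta>0$ needs an argument. There are countably many triples $(D,\gamma,\varepsilon)$ as in (R) with rational $\varepsilon<2-|D|$. For each of them, glue sufficiently accurate solutions along a cofinal sequence in $C_D$ starting at $\gamma$. This gives a tuple in $T_\delta$, of norm less than $2$, that satisfies both inequalities in (R). List the coordinates of all these tuples as vectors $s_k$ with distinct even indices, and put $s_k=0$ for the other indices.

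The space $T_\delta$ is nonseparable. Indeed, take $\delta_n\uparrow\delta$, and let $v_n=x^{\delta_n+1}_{2k}$ with $k$ so large that $|v_n|_{\delta_n}\le2^{-n-3}$. The glued sums $\sum_{n\in a}v_n$, for $a\subseteq\omega$, are at mutual distance at least $1/2$.

So the quotient of $T_\delta$ by the closed span $F$ of $X_{<\delta}\cup\{s_k:k<\omega\}$ is infinite-dimensional. Choose a biorthogonal sequence $(z_k,\varphi_k)$ in $T_\delta\times F^\perp$. Put $t^\delta_k=s_k+a_kz_k$, with $a_k>0$ small enough to preserve the strict inequalities. Then (R) holds, and applying the $\varphi_k$ proves (I). ∎

## 6. Defeating names for functionals

In this section and the next, $t$ is a regular system of length $\omega_1$ with space $X$.

A *test* consists of:

- a ccc poset $\mathbb P$ on a subset of $\omega_1$;
- intervals $I_\xi=(\alpha_\xi,\beta_\xi]$, $\xi<\omega_1$, with $\alpha_\xi^*<\beta_\xi<\alpha_{\xi'}$ for $\xi<\xi'$;
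- $\mathbb P$-names $\dot f_\xi$ for linear functionals on the ground model space $X$.

We require that $\mathbb P$ forces:

**(T1)** $\dot f_\xi$ vanishes on $X_{\alpha^*_\xi}$;

**(T2)** $|\dot f_\xi(x)|\le2\|x\|_{I_\xi}$ for $x\in X$;

**(T3)** $\dot f_\xi(v)>1/2$ for some $v\in B_{X_{\beta_\xi}}$.

We use nice names for the reals $\dot f_\xi(x)$, so tests belong to $H(\omega_2)$. Tests with trivial $\mathbb P$ exist by Lemma 3(b).

Write $c\cdot z=\sum_{j\in K}c_jz_j$. A *task* is a triple $(q,c,k)\in\mathbb P\times\mathbb Q^K\times K$ with $c_k\ne0$.

A tube of length $\omega_1$ *defeats* the test on $\Lambda\subseteq\omega_1$ with constants $(\rho_k)_{k\in K}$ if every task $(q,c,k)$ has uncountably many blocks $(\gamma,\gamma^+]$ with the following property. There are $r\le q$ and $\xi,\xi'\in\Lambda$ such that $I_\xi\cup I_{\xi'}\subseteq(\gamma,\gamma^+]$ and
$$r\Vdash\ \min\{\dot f_\xi(c\cdot z),\dot f_{\xi'}(c\cdot z)\}<-\tfrac13\rho_k|c_k|\qquad\text{for all }z\in Z_\gamma. \tag{1}$$

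Now fix a finite list of tubes of length $\omega_1$ with disjoint index sets. Let $K$ be the union of their index sets and $C$ the intersection of their clubs. Threads of the list, on $(\min C,\omega_1)$, and solutions for the list are obtained by juxtaposition.

Fix also a test, an uncountable $\Lambda\subseteq\omega_1$, and numbers $\eta,\rho_k\in(0,1]$. Put
$$U=\bigcup_{\xi\in\Lambda}I_\xi,\qquad h_k(\zeta)=\eta+2\rho_k1_U(\zeta).$$
A tuple $z$ is *$h$-close* on an interval if some thread $g$ of the list satisfies $\|z_k(\zeta)-g_k(\zeta)\|_1\le h_k(\zeta)$ there, for all $k\in K$.

**Lemma 5.** *Suppose that $\sup(\|g_k(\zeta)\|_1+h_k(\zeta))<2$, the supremum being over all $k$, $\zeta$ and threads $g$ of the list. Then there is a tube $H$ indexed by $K$, with $C_H\subseteq C$, which defeats the test on $\Lambda$ with constants $(\rho_k)$ and all of whose threads are $h$-close.*

*Proof.* **Step 1: one functional.** For $\gamma\in C$, choose $\gamma_1,\hat\gamma\in C$ and $\xi=\xi(\gamma)\in\Lambda$ with
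$$\gamma^*\le\gamma_1\le\alpha_\xi<\beta_\xi<\hat\gamma.$$
Let $\gamma'\in C$ with $\gamma'\ge\hat\gamma$, and let $(q,c,k)$ be a task. We claim that there is $r\le q$ such that, for every $\varepsilon>0$, some $z\in(X_{\gamma'})^K$ satisfies
$$|z|_\gamma<3\varepsilon,\qquad z\text{ is }(h-\tfrac\eta2)\text{-close on }(\gamma,\gamma'],\qquad r\Vdash\dot f_\xi(c\cdot z)>\tfrac12\rho_k|c_k|. \tag{2}$$

Take an $\eta/8$-solution $u$ on $(\gamma_1,\gamma']$. Replacing $u$ by $-u$ if necessary, choose $r\le q$ and $v\in B_{X_{\beta_\xi}}$ such that $r$ forces $\dot f_\xi(c\cdot u)\ge0$ and $\dot f_\xi(v)>1/2$.

Given $\varepsilon\le\eta/8$, take an $\varepsilon$-solution $s$ on $(\gamma,\gamma_1]$. Lemma 3(c) gives $u'\in(X_{\gamma^*})^K$ and $v'\in X_{\alpha_\xi^*}$ with
$$\|u'\|\le\eta/8,\quad|u-u'|_\gamma<\varepsilon,\qquad\|v'\|\le1,\quad|v-v'|_{\alpha_\xi}<\varepsilon.$$
Let $p$ be the tuple whose $k$th coordinate is $\operatorname{sgn}(c_k)\rho_k(v-v')$ and whose other coordinates are zero. Put $z=s+u-u'+p$. Clearly $|z|_\gamma<3\varepsilon$.

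Compare $z$ with the thread obtained by splicing the threads for $s$ and $u$ at $\gamma_1$. On $(\gamma,\gamma_1]$ the error is at most $2\varepsilon+\eta/4\le\eta/2$. On $(\gamma_1,\gamma']$ both $s$ and $u'$ vanish. There the error is at most $\eta/8+\varepsilon$, except in coordinate $k$ on $I_\xi$, where it is at most $\eta/8+2\rho_k$.

Finally, by (T1), $\dot f_\xi$ kills $v'$ and the coordinates of $s$ and $u'$. This proves (2).

**Step 2: both signs.** Let $C_1\subseteq C$ be a club of ordinals closed under $\gamma\mapsto\hat\gamma$. Assign a task to each countable ordinal so that every task occurs stationarily often.

Let $\gamma<\gamma'$ be in $C_1$, and let $(q,c,k)$ be the task of $\gamma$. Apply Step 1 on $(\gamma,\hat\gamma]$ to get $r_1\le q$. Apply it again on $(\hat\gamma,\gamma']$, with the task $(r_1,c,k)$, to get $r\le r_1$. For small $\varepsilon$, let $z^1,z^2$ be the corresponding tuples and put $z=z^1-z^2$.

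Then $|z|_\gamma<6\varepsilon$, and $z$ is $h$-close on $(\gamma,\gamma']$. By (T2), $\dot f_{\xi(\hat\gamma)}$ kills $c\cdot z^1$, and $|\dot f_{\xi(\gamma)}(c\cdot z^2)|\le6\varepsilon\|c\|_1$. So for all small $\varepsilon$, the condition $r$ forces
$$\dot f_{\xi(\gamma)}(c\cdot z)>\tfrac13\rho_k|c_k|,\qquad\dot f_{\xi(\hat\gamma)}(c\cdot z)<-\tfrac13\rho_k|c_k|.$$
Let $Z^{\gamma,\gamma'}$ consist of the tuples $\pm z$ obtained from a sequence of such $\varepsilon$ tending to $0$. This set satisfies (1).

**Step 3: limit levels.** Apply Lemma 2(a) to a function that codes $C_1$ and, at each $\gamma'\in C_1$, the sequence $(Z^{\gamma,\gamma'})_{\gamma\in C_1\cap\gamma'}$. Let $C'$ be the intersection of the resulting club with $C_1$. Put
$$H=(C',(Z^{\gamma,\gamma^+})_{\gamma\in C'}),$$
with successors taken in $C'$. Then $H{\restriction}\delta\in N_\delta$ for every limit point $\delta$ of $C'$.

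A thread of $H$ is $h$-close on each block. A limit point of $C'$ is a limit point of every club in the list, so threads of the list may take any values in the unit ball there. By splicing, every thread of $H$ is $h$-close on its whole domain. In particular $|H|<2$.

We prove by induction on $\delta\in C'$ that $H$ has $\varepsilon$-solutions on $(\gamma,\delta]$ for all $\gamma\in C'\cap\delta$ and $\varepsilon>0$. On a single block, suitable members of $Z^{\gamma,\gamma^+}$ are such solutions. Adding solutions handles the successor step. If $\delta$ is a limit point of $C'$, then $H{\restriction}\delta\in N_\delta$ is a tube by the induction hypothesis. The even numbers $j_k$ given by (R) yield the solution $(x^\delta_{j_k})_{k\in K}$.

Thus $H$ is a tube. It defeats the test because every task is assigned to uncountably many points of $C'$. ∎

## 7. Generic levels

Let $M$ be a good model with $t\in M$, and let $\delta=M\cap\omega_1$. We describe a procedure that produces a sequence $(s_k)_{k<\omega}$ in $T_\delta$. Any outcome is called *generic for $(M,t)$*. It is a candidate for level $\delta$, and need not equal $(t_k^\delta)$.

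**Bookkeeping.** Partition $\omega$ into finite nonempty sets $K_n$. Choose tubes $D_n\in M$ of length $\omega_1$ indexed by $K_n$, points $\gamma_n\in C_{D_n}\cap\delta$, and positive rationals $\varepsilon_n$ with $|D_n|+2\varepsilon_n<2$. Arrange that, up to relabelling the indices, every such triple occurs with $K_n$ consisting of even numbers. The odd numbers can be filled with trivial tubes.

Enumerate the tests in $M$ as $(\tau_i)_{i<\omega}$. Fix a function $i(n)\le n$ taking every value infinitely often. Put
$$K_{\le n}=\bigcup_{m\le n}K_m,\qquad\eta_n=2^{-n-2}\min_{m\le n}\varepsilon_m,\qquad\rho_{k,i}=2^{-i-3}\varepsilon_m\quad(k\in K_m).$$

**Separating the tests.** Choose uncountable sets $\Lambda_n\in M$ so that the unions $U_n$ of the intervals of $\tau_{i(n)}$ indexed by $\Lambda_n$ satisfy
$$U_n\cap U_l=\varnothing\quad\text{whenever }i(l)\le n<l. \tag{3}$$
To do this, keep at step $n$ an uncountable reserve of indices, in $M$, for each $\tau_i$ with $i\le n$. Finitely many uncountable families of successive intervals can be thinned to uncountable families with pairwise disjoint unions. So we can take $\Lambda_n$ from the reserve of $\tau_{i(n)}$ and shrink all the reserves so that their intervals miss $U_n$.

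**Refining the tubes.** Recursively choose $H_n\in M$ as in Lemma 5 for the list $(H_{n-1},D_n)$, or just $(D_0)$ if $n=0$. Use the test $\tau_{i(n)}$, the set $\Lambda_n$, and the error function
$$h^n_k=\eta_n+2\rho_{k,i(n)}1_{U_n}\qquad(k\in K_{\le n}).$$
By (3), if $\zeta\in U_n\cap U_l$ and $n<l$, then $i(l)>n\ge i(n)$. So each test contributes at most once at any given $\zeta$. For $k\in K_m$ this gives
$$\sum_{l\ge m}h_k^l(\zeta)\le\varepsilon_m\quad\text{for all }\zeta,\qquad\sum_{l>n}h^l_k(\zeta)\le2^{-n}\quad\text{for }n\ge m,\ \zeta\in U_n. \tag{4}$$
The $K_m$-part of a thread of $H_n$ is within $\sum_{m\le l\le n}h^l$ of a thread of $D_m$. Hence the first inequality in (4) verifies the hypothesis of Lemma 5 at every step. By elementarity, $H_n$ can be found in $M$.

**Gluing.** Choose $\delta_n\in C_{H_n}$ increasing to $\delta$, with $\delta_n>\gamma_n$. The clubs $C_{H_n}$ decrease, and $C_{H_n}\subseteq C_{D_n}$. Take an $\eta_n$-solution $u^n$ for $D_n$ on $(\gamma_n,\delta_n]$ and an $\eta_n$-solution $w^n$ for $H_n$ on $(\delta_n,\delta_{n+1}]$. Define
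$$s_k=u^m_k+\sum_{n\ge m}w^n_k\in T_\delta\qquad(k\in K_m).$$

**Lemma 6.** *Let $(s_k)$ be generic for $(M,t)$.*

(a) *Take a test in $M$, a filter $G$ generic over $V$ for its poset, and an element $y$ of the completion of $X$ in $V[G]$. Suppose $y{\restriction}\delta=x_0+\sum_kc_ks_k$, where $x_0$ is in the closure of $X_{<\delta}$ and $0\ne c\in\ell_1^{V[G]}$. Then $\liminf_{\xi\uparrow\delta}f_\xi(y)<0$.*

(b) *Appending $(s_k)$ to $t{\restriction}\delta$ gives a regular system.*

(c) *Let $t'$ be a regular system of length $\omega_1$ with $t'{\restriction}\delta=t{\restriction}\delta$, and let $M'\ni t'$ be good with $M'\cap\omega_1=\delta$. Then $(s_k)$ is generic for $(M',t')$.*

*Proof.* On $(\delta_l,\delta_{l+1}]$, the tuple $(s_k)_{k\in K_{\le l}}$ is within $\sum_{j\ge l}\eta_j$ of a thread of $H_l$. Every block $(\gamma,\gamma^+]$ of $H_n$ with $\delta_n\le\gamma<\delta$ lies in one such interval with $l\ge n$. By the second inequality in (4), the set $Z_\gamma$ of $H_n$ therefore contains a tuple $z$ with
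$$\|s_j-z_j\|_{U_n\cap(\gamma,\gamma^+]}\le2^{1-n}\qquad(j\in K_{\le n}). \tag{5}$$

(a) Let the test be $\tau_i$, and fix $k$ with $c_k\ne0$. Choose $c^n\in\mathbb Q^{K_{\le n}}$ with $\|c^n-c\|_1\to0$. Consider $n$ with $i(n)=i$ and $c^n_k\neq0$, and let $\delta_n\le\nu<\delta$.

The conditions $r$ that witness (1) for $H_n$, $\Lambda_n$, $c^n$ and $k$ at some block above $\nu$ form a dense set belonging to $M$. This set includes a maximal antichain belonging to $M$. The antichain is countable, so it is a subset of $M$. Thus some such $r$ lies in $G\cap M$, and its witnesses $\gamma,\xi,\xi'$ can be taken in $M$.

Take $z\in Z_\gamma$ as in (5). By (1) and (T2), one of the two indices, say $\xi$, satisfies
$$f_\xi(y)\le-\tfrac13\rho_{k,i}|c^n_k|+2\bigl(\|x_0\|_{I_\xi}+2\|c-c^n\|_1+2^{1-n}\|c^n\|_1\bigr).$$
As $\nu\uparrow\delta$, we have $\xi\to\delta$ and $\|x_0\|_{I_\xi}\to0$. Now let $n\to\infty$ with $i(n)=i$. Since $\rho_{k,i}$ does not depend on $n$,
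$$\liminf_{\xi\uparrow\delta}f_\xi(y)\le-\tfrac13\rho_{k,i}|c_k|<0.$$

(b) The tuple $(s_k)_{k\in K_m}$ has norm less than $\varepsilon_m$ on $[0,\gamma_m]$. By (4) and splicing, it is within $2\varepsilon_m$ of a thread of $D_m$ on $(\gamma_m,\delta)$. Hence $\|s_k\|\le2$, and (R) holds for the restrictions to $\delta$ of all tubes of length $\omega_1$ in $M$.

Every tube $D\in N_\delta$ of length $\delta$ is such a restriction. Indeed, let $D'\in M$ collapse to $D$. Each $Z_\gamma$ comes with an enumeration, so it is hereditarily countable in $N_\delta$. Therefore $D'{\restriction}\delta=D$. The requirements on blocks, a common rational bound below $2$, and the existence of solutions hold for all points of $C_{D'}$ in $M$. By elementarity they hold for all points of $C_{D'}$.

For (I), suppose $y=\sum c_ks_k\in X_{<\delta}$ with $c\ne0$. Take a test in $M$ with trivial poset. By (T2), $f_\xi(y)\to0$ as $\xi\uparrow\delta$, contradicting (a).

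(c) Both $M$ and $M'$ collapse to $N_\delta$. The resulting isomorphism $M\to M'$ fixes hereditarily countable sets and sends $t$ to $t'$. Each requirement on $D_n,\tau_i,\Lambda_n,H_n$ is a first-order statement in $H(\omega_2)$ about $t$ and finitely many of these objects, apart from the exhaustiveness of the two enumerations. So the isomorphism carries our choices to valid choices for $(M',t')$. It does not change the restrictions of the tubes to $\delta$, and the gluing uses only those restrictions. ∎

## 8. Proof of Theorem A

### The space

Construct a regular system $t$ by recursion. At a limit $\delta>0$, ask whether there are a regular system $t'$ of length $\omega_1$ extending $t{\restriction}\delta$ and a good $M\ni t'$ with $M\cap\omega_1=\delta$. If so, choose such a pair and let $(t^\delta_k)_k$ be generic for $(M,t')$. Otherwise use Lemma 4.

The resulting system is regular by Lemma 6(b). By Lemma 6(c),
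$$(t^{M\cap\omega_1}_k)_k\text{ is generic for }(M,t)\text{ for every good }M\ni t. \tag{6}$$

Let $X$ be the space of $t$. In a ccc extension, $t$ is still a system. Indeed, by induction the spaces it defines are the completions of the old ones, and (I) is a $\Pi^1_1$ statement about a countable object, so it is absolute. Thus Lemma 3 applies to the completion $\widehat X=\bigcup_\delta\widehat X_\delta$, which has density $\omega_1$.

**Proposition 7.** *In any ccc extension, let $f_\nu$ $(\nu<\omega_1)$ be nonzero members of $\widehat X^*$ such that $f_\nu$ vanishes on $\widehat X_\nu$. Then there is $\delta<\omega_1$ with*
$$\{y\in\widehat X:f_\nu(y)\ge0\text{ for all }\nu<\delta\}\subseteq\widehat X_\delta.$$

*Proof.* Normalize the $f_\nu$. Suppose that for each $\delta$ there is $y_\delta\notin\widehat X_\delta$ with $f_\nu(y_\delta)\ge0$ for all $\nu<\delta$.

The two sequences are coded by a subset of $\omega_1$. Under CH, a ccc complete Boolean algebra completely generated by $\omega_1$ elements has size at most $\omega_1$. So we may assume that the forcing has size at most $\omega_1$. Passing below a condition, we may also assume that it forces all our hypotheses.

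By Lemma 3(b) and the ccc, there is a ground model function $\nu\mapsto\beta(\nu)>\nu$ for which it is forced that $|\dot f_\nu(x)|\le2\|x\|_{(\nu,\beta(\nu)]}$ on $X$ and that $\dot f_\nu(v)>1/2$ for some $v\in B_{X_{\beta(\nu)}}$. Recursively choose $\alpha_\xi$ above all earlier $\beta_{\xi'}$, and put $\nu_\xi=\alpha^*_\xi$ and $\beta_\xi=\beta(\nu_\xi)$. The names $\dot f_{\nu_\xi}$ and the intervals $(\alpha_\xi,\beta_\xi]$ form a test.

Take a good $M$ containing $t$ and this test, and let $\delta=M\cap\omega_1$. By Lemma 3(a), $c=y_\delta(\delta)\ne0$ and $y_\delta{\restriction}\delta=x_0+\sum c_kt^\delta_k$ with $x_0$ in the closure of $X_{<\delta}$. By (6) and Lemma 6(a), $f_{\nu_\xi}(y_\delta)<0$ for some $\xi<\delta$. Since $\nu_\xi\in M$, we have $\nu_\xi<\delta$, a contradiction. ∎

Fix a ccc extension. We verify the three assertions of Theorem A there.

### (1) Semi-biorthogonal systems

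Suppose $(y_\alpha,g_\alpha)_{\alpha<\omega_1}$ is semi-biorthogonal. Let $Y_\alpha$ be the closed span of $\{y_\beta:\beta<\alpha\}$. Then $Y=\bigcup_\alpha Y_\alpha$ is nonseparable.

Given $\nu$, choose $\alpha$ with $\operatorname{dist}(x,Y_\alpha)=\operatorname{dist}(x,Y)$ for all $x$ in the separable space $\widehat X_\nu$. For $y\in Y$ and $x\in\widehat X_\nu$ we then have $\operatorname{dist}(y,Y_\alpha)\le2\|y-x\|$. Hence
$$|g_\alpha(y)|\le2\|g_\alpha\|\operatorname{dist}(y,\widehat X_\nu)\qquad(y\in Y).$$
By Hahn–Banach, $g_\alpha{\restriction}Y$ extends to a nonzero functional $f_\nu$ vanishing on $\widehat X_\nu$. Every $f_\nu$ is nonnegative on every $y_\beta$. Proposition 7 gives $Y\subseteq\widehat X_\delta$ for some $\delta$, a contradiction.

### (2) Properties (C) and $(\mathcal E)$

Suppose (C) fails. Since $\widehat X$ has weight $\omega_1$, there is a decreasing chain $(F_\alpha)_{\alpha<\omega_1}$ of nonempty closed convex sets with empty intersection.

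Following Pol, we may choose the chain so that
$$\varepsilon=\inf_x\sup_\alpha\operatorname{dist}(x,F_\alpha)>0.$$
Otherwise we could successively intersect the chain with closed balls of radius $2^{-n}$, keeping all its members nonempty. The centres would converge to a point of $\bigcap_\alpha F_\alpha$.

For each $\nu$, separability gives $\alpha(\nu)$ with $\operatorname{dist}(\widehat X_\nu,F_{\alpha(\nu)})\ge\varepsilon$. By separation, some $f_\nu$ vanishes on $\widehat X_\nu$ and is positive on $F_{\alpha(\nu)}$. Take $\delta$ from Proposition 7 and $y\in\bigcap_{\nu\le\delta}F_{\alpha(\nu)}$. Then $y\in\widehat X_\delta$ and $f_\delta(y)>0$, a contradiction. So (C) holds.

By Lemma 3(b), every countable subset of $B_{\widehat X^*}$ lies in a set $\{f:|f(\cdot)|\le|\cdot|_\beta\}$. This set is compact and metrizable, because $|\cdot|_\beta$ is a separable seminorm. Pol's characterization of (C) now gives $(\mathcal E)$.

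### (3) Tightness

In the ground model, apply Lemma 5 to the trivial tube with $K=\{0\}$, a test with trivial poset, $\Lambda=\omega_1$, and $\eta=\rho_0=1/4$. Take $c=1$. For uncountably many blocks $(\gamma,\gamma^+]$ of the resulting tube we obtain a pair $(f_\xi,f_{\xi'})$ with $I_\xi\cup I_{\xi'}\subseteq(\gamma,\gamma^+]$ and
$$\min\{f_\xi(z),f_{\xi'}(z)\}<-1/12\qquad(z\in Z_\gamma).$$

Regard these pairs as points of $(2B_{\widehat X^*})^2$. By (T1), $(0,0)$ is in their closure. Any countably many of the blocks lie in a single interval with endpoints in the club of the tube. Let $w$ be a $1/48$-solution on that interval. By (T2), all the corresponding pairs satisfy $\min\{f_\xi(w),f_{\xi'}(w)\}<-1/24$.

So $(0,0)$ is not in the closure of any countable set of these pairs. Hence $(B_{\widehat X^*})^2$ has uncountable tightness, and by Malykhin's theorem so does $B_{\widehat X^*}$. This completes the proof of Theorem A. ∎
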